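\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\newtheorem{Res}{Theorem}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lemme}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Rem}[Thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Cone}{\mathbf{C}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Reg}{Reg}
\title{Flat tori with a singular isoperimetric region and a profile that is not semianalytic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle
\tableofcontents

\section{Introduction}
\subsection{A singularity theorem}

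We show that an isoperimetric region of a flat torus can be singular, and we compute the effect of the singularity on the isoperimetric profile. We write $P$ for the perimeter and $\omega_n$ for the volume of the unit ball of $\R^n$.

\begin{Def}
The \textbf{isoperimetric profile} of a Riemannian manifold is the function $I(v):=\inf\{P(E): Vol(E)=v\}$. A set that attains the infimum is an \textbf{isoperimetric region}.
\end{Def}

In dimension $n$, the boundary of an isoperimetric region is smooth outside a closed set of dimension at most $n-8$ \cite{GMT83,Mor03}. Nardulli proved that an isoperimetric region close to a smooth domain is bounded by a small normal graph \cite{Nar18}. Using this, Grimaldi, Nardulli and Pansu showed that the profile of a compact real analytic manifold is semianalytic near every volume whose isoperimetric regions are all smooth, hence near every volume if $n\le7$. They asked whether the use of regularity can be avoided \cite[Theorem 3 and Question 3]{GNP09}. It cannot, even for flat metrics.

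\begin{Res}\label{T1}
There is $n_0$ such that, for every $n\ge n_0$ and every $\ell\geq\ell_0(n)$, the flat torus $\R^n/(\Z^2\times\ell\Z^{n-2})$ has the following properties.
\begin{enumerate}
\item For each volume $v=\omega_nr^n$ with $\frac35\le r\le\frac45$, the isoperimetric region is unique up to translation.
\item For one of these volumes, $v_*=\omega_nr_*^n$, its boundary has exactly one singular point. The tangent cone there is the Lawson cone
\[\Cone=\{(y,x)\in\R^2\times\R^{n-2}:|x|^2=(n-3)|y|^2\}.\]
Moreover $r_*\to1/\sqrt2$ as $n\to\infty$.
\item Let $\beta$ be the irrational number $2(n-1)\big/\big(n-1-\sqrt{(n-5)^2-8}\,\big)$. The profile is smooth on an open interval with right endpoint $v_*$, and its derivative of order $\lceil\beta\rceil$ satisfies
\begin{equation}\label{exponent}
\big|I^{(\lceil\beta\rceil)}(v)\big|=(v_*-v)^{\beta-\lceil\beta\rceil+o(1)}\qquad\text{as }v\uparrow v_*.
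\end{equation}
In particular $I$ is not semianalytic in any neighborhood of $v_*$.
\end{enumerate}
\end{Res}

\begin{Rem}
The last assertion follows from \eqref{exponent}. A continuous semianalytic function of one variable has convergent one-sided Puiseux expansions. So, to the left of $v_*$, each of its derivatives either vanishes or is comparable to a rational power of $v_*-v$.
\end{Rem}

\begin{Rem}
We obtain $n_0$ by compactness and do not compute it. Nothing is claimed for $8\le n<n_0$, or for the cubic torus.
\end{Rem}

\subsection{Previous results}

The first singular isoperimetric regions were constructed by Niu \cite{Niu23}. Marshall-Stevens and Niu then realized many other singular sets \cite{MN26}. Both constructions use smooth metrics built for the purpose by cutting and stretching. In dimension eight, the regions are smooth for a generic metric and volume \cite{MNP25}. We know of no earlier singular example in a homogeneous space, and of no earlier compact analytic manifold whose profile is not semianalytic.

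Pedrosa and Ritor\'e found that in $S^1\times\R^q$, with $q$ large, some isoperimetric regions are neither balls nor tubes \cite{PR99}. These regions are smooth. In the physics of black holes, Kol proposed that a change of topology can occur through a cone \cite{Kol02}, and Emparan and Suzuki studied this in the limit of large dimension \cite{ES19}. We borrow that picture, but none of their results.

\subsection{Some applications of Theorem \ref{T1}}

Theorem \ref{T1} also holds in $(\R^2/\Z^2)\times\R^{n-2}$, where we prove it first. The singular boundary lifts to a doubly periodic embedded hypersurface of $\R^n$, with nonzero constant mean curvature and a lattice of isolated singularities.

Our regions are symmetric in all the coordinate hyperplanes. By reflection, the relative profile of the box $[0,\frac12]^2\times[0,\frac\ell2]^{n-2}$ equals $2^{-n}I(2^nv)$ near $2^{-n}v_*$. Thus the profile of a rectangular box need not be semianalytic either.

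\subsection{Sketch of the proof of Theorem \ref{T1}}

When $n$ is large, an isoperimetric region of volume $\omega_nr^n$ resembles a metric ball of radius $r$. For $r>\frac12$ this ball overlaps itself in the two short directions. It leaves a hole around $p=(\frac12,\frac12,0,\dots,0)$, which closes at $r=1/\sqrt2$. By symmetry, a boundary that passes through $p$ is singular there. The difficulty is to show that the minimizers do not jump across $p$. We do this by proving uniqueness, which implies continuous dependence on the volume.

Just before the hole closes, it is modelled on a leaf of the Hardt--Simon foliation of $\Cone$. A high derivative of $I$ concentrates at the scale of the hole. Its leading term is proportional to one coefficient, of high order, in the expansion of the leaf at infinity. We prove that this coefficient is not zero.

\subsection{Plan of the article}
\begin{enumerate}
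\item Section \ref{S2} recalls the classical results that we use and describes the isoperimetric regions of $(\R^2/\Z^2)\times\R^{n-2}$ as graphs.
\item Section \ref{S3} proves uniqueness and nondegeneracy in large dimension, namely Theorem \ref{TU}.
\item Section \ref{S4} treats the singular volume and completes the proof of Theorem \ref{T1}.
\end{enumerate}

\section{Structure Theory}\label{S2}
\subsection{Notations}

Let $q\ge8$, $d=q+1$, $n=q+2$, $\T=\R^2/\Z^2$ and $M=\T\times\R^q$. Points of $M$ are written $z=(y,x)$, and $|y|$ is the distance to $0$ in $\T$. Set $p=((\frac12,\frac12),0)$. Let $G$ be the group generated by $O(q)$ and the reflections $y_k\mapsto-y_k$, $k=1,2$. \emph{Invariant} means $G$-invariant. The map $\sigma$ exchanges $y_1$ and $y_2$.

For an isoperimetric region $E$, taken open, let $\Sigma=\partial E$ and let $\nu$ be the outward normal. Let $H=\dv_\Sigma\nu$ be the mean curvature and $A$ the second fundamental form. We write $\nu_1,\nu_2$ for the components of $\nu$ along $y_1,y_2$, and we set
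\[c=\frac{\nu\cdot x}{|x|},\qquad r_H=\frac dH,\qquad L=\Delta_\Sigma+|A|^2,\qquad\Q(f)=\int_\Sigma|\nabla f|^2-|A|^2f^2 .\]
An outward normal variation $f$ changes $H$ by $-Lf$.

\subsection{Classical results}

\textbf{(R1)} Isoperimetric regions of $M$ exist for all volumes and are bounded. The regular part $\Reg\Sigma$ is analytic, with $H$ constant, and the singular set has dimension at most $d-7$. The regions are almost minimizers of perimeter. In particular their blow-ups minimize perimeter, and $L^1$ convergence to a region implies Hausdorff convergence of the boundaries, which is smooth near regular points of the limit. See \cite{GMT83,Mor03,Rit23}.

\textbf{(R2)} Closed subsets of $\Sigma$ of dimension less than $d-2$ have zero capacity. So the singular set and $\Sigma\cap\{x=0\}$ can be ignored when integrating by parts with \emph{admissible} functions, that is, bounded functions of finite Dirichlet integral. One has $|A|\in L^2$, and $\Q(f)\ge0$ for admissible $f$ of mean zero. See \cite{MR02,Rit23}.

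\textbf{(R3)} A closed embedded $O(q)$-invariant minimal hypersurface of $S^{q+1}$ is a great sphere or the link of $\Cone$. This is Otsuki's theorem \cite{Ots70}; see also \cite{AHL15}.

\textbf{(R4)} The cone $\Cone$ is area minimizing. Each side of $\Cone$ contains a smooth area minimizing hypersurface, unique up to dilation, on which $z\cdot\nu\ne0$ \cite{HS85}. These hypersurfaces are called \emph{leaves}. An area minimizing boundary in $\R^n$ with tangent cone $\Cone$ at infinity is a translate of $\Cone$ or of a leaf \cite{SS86,ES23}.

\textbf{(R5)} A complete graph in $\R^3$ which translates upwards with unit speed under mean curvature flow is convex. It is either a translate of the \emph{bowl}, or a graph over a strip, asymptotic to the two vertical planes that bound the strip. The bowl is an entire rotational graph. At distance $s\to\infty$ from its axis, its height and slope are asymptotic to $s^2/2$ and $s$. See \cite{Wan11,SX20,HIMW19}.

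\subsection{Symmetry and monotonicity}

The arguments of this subsection are classical. Reflection in bisecting hyperplanes goes back to Hsiang, and nodal domains were used in this way by Ritor\'e and Ros; see \cite{Ros05}.

\begin{Lemme}\label{uc}
Let $E$ be an isoperimetric region of $M$. Then $H>0$ and $\Reg\Sigma$ is connected. Moreover:
\begin{enumerate}
\item[(a)] An isoperimetric region whose boundary shares a nonempty open piece with $\Sigma$ equals $E$.
\item[(b)] An admissible $f$ of mean zero with $\Q(f)=0$, which vanishes on a nonempty open set, is zero.
\end{enumerate}
\end{Lemme}
\begin{proof}
A point of $\Sigma$ where $|x|$ is maximal is regular, because its tangent cones lie in a half-space. Comparison with a cylinder gives $H>0$. If $\Reg\Sigma$ were disconnected, a locally constant function of mean zero would have $\Q<0$.

Assertion (a) follows by analytic continuation, since removing a singular set does not disconnect the regular parts. In (b), $f$ minimizes $\Q$ among functions of mean zero. Hence $Lf$ is constant and $f$ is analytic on $\Reg\Sigma$.
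\end{proof}

\begin{Lemme}\label{sym}
After a translation, $E=\{|x|<R(y)\}$, where $R\ge0$ is continuous on $\T$ and smooth where positive. The function $R$ is even in each $y_k$, and nonincreasing in $y_k\in[0,\frac12]$.
\end{Lemme}
\begin{proof}
Take a hyperplane $\{x\cdot e=t\}$, or a pair $\{y_k=t\}\cup\{y_k=t+\frac12\}$, which bisects the volume. Reflecting the half of smaller perimeter gives an isoperimetric region, which equals $E$ by Lemma \ref{uc}(a). So, after a translation, $E$ is even in every coordinate. Every hyperplane $\{x\cdot e=0\}$ then bisects $E$, and $E$ is invariant.

The component $j$ of $\nu$ along a coordinate is odd in that coordinate and satisfies $Lj=0$. Its positive and negative parts on one half of $\Sigma$, extended by zero, have $\Q=0$. By Lemma \ref{uc}(b), one of them vanishes. Translating by $\frac12$ if necessary, we get $\nu_k\ge0$ for $0<y_k<\frac12$. Since $\int_\Sigma x\cdot\nu>0$, we also get $c\ge0$.

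Points with $x\ne0$ are regular, since their orbits have dimension $d-2$. At these points $c>0$, by the strong maximum principle and analyticity. Hence $\Sigma\cap\{x\neq0\}$ is a smooth graph $|x|=R(y)$ over an open subset of $\T$. The extension of $R$ by zero is continuous because $\Sigma$ is compact.
\end{proof}

We call such a region \textbf{centered}. Put $W=\sqrt{1+|\nabla R|^2}$ and $X=\nabla R/W$. Then $c=1/W$, and on $\{R>0\}$
\begin{equation}\label{eq}
\dv X=\frac{(q-1)c}{R}-H,\qquad Lc=\frac{(q-1)c}{R^2}.
\end{equation}
The second identity expresses that $c\,x_1/|x|$ is a Jacobi field.

\subsection{A priori estimates on the gradient}

\begin{Lemme}\label{grad}
A centered region satisfies $RW\le r_H$. Equivalently, $\sqrt{r_H^2-R^2}$ is $1$-Lipschitz on $\T$. Moreover, for every Lipschitz function $g$ on $\T$,
\begin{equation}\label{hardy0}
\int_\T R^{q-2}(q-1-HR)g^2\le\frac2{q-1}\int_\T R^q|\nabla g|^2 .
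\end{equation}
\end{Lemme}
\begin{proof}
Let $j=c\,x_1/|x|$. The function $j-x_1/r_H$ vanishes on $\{x_1=0\}$. On $\{x_1>0\}$ its Laplacian is $(H^2/d-|A|^2)j\le0$. So it is nonnegative there, which means $c\ge R/r_H$.

Test \eqref{eq} with $(R^{q-1}-t)_+g^2$ and let $t\downarrow0$. Since $X\cdot\nabla R+c=W$,
\begin{align*}
\int R^{q-2}\big((q-1)W-HR\big)g^2&=-2\int R^{q-1}g\,X\cdot\nabla g\\
&\le\frac{q-1}2\int R^{q-2}|X|^2g^2+\frac2{q-1}\int R^q|\nabla g|^2 .
\end{align*}
Finally $W=(1-|X|^2)^{-1/2}\ge1+|X|^2/2$.
\end{proof}

Let $D=\{0\le y_2\le y_1\le\frac12\}$. A centered region $E$ is of \textbf{type 1} if $R\ge R\circ\sigma$ on $D$. It is of \textbf{type 2} if $\sigma E$ is of type 1.

\begin{Lemme}\label{type}
Every centered region is of type $1$ or of type $2$. If it is of type $1$, then $y_2\nu_1\le y_1\nu_2$ over $D\cap\{R>0\}$.
\end{Lemme}
\begin{proof}
On the square $[-\frac12,\frac12]^2$, replace $R$ by $\max(R,R\circ\sigma)$ where $|y_1|>|y_2|$, and by $\min(R,R\circ\sigma)$ elsewhere. The square of the new function is Lipschitz on $\T$, because $R^2$ is and $R=R\circ\sigma$ on the diagonals. The volume $\omega_q\int R^q$ and the perimeter $q\omega_q\int R^{q-1}W$ are unchanged. By Lemma \ref{uc}(a), the new region is $E$ or $\sigma E$. This proves the first assertion.

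Let $E$ be of type 1. Over $D$, the function $j=y_1\nu_2-y_2\nu_1$ comes from a rotation, so $Lj=0$. It vanishes for $y_2=0$ and equals $\nu_2/2\ge0$ for $y_1=\frac12$. On the diagonal $\partial_1R\ge\partial_2R$, so $j\ge0$ there too. Hence its negative part $f$, extended by zero, has $\Q(f)=0$. Apply Lemma \ref{uc}(b) to $f$ minus its mirror image under $y_1\mapsto-y_1$. It gives $f=0$.
\end{proof}

\subsection{Location of the singular points}

\begin{Lemme}\label{cones}
The boundary of a nontrivial $O(q)$-invariant perimeter minimizing cone in $\R^n$ is a hyperplane or $\Cone$. A singular point of a centered region satisfies $x=0$ and $2y\in\Z^2$.
\end{Lemme}
\begin{proof}
Such a cone is regular where $x\ne0$. Suppose that it is invariant under the translations in some direction of $\R^2$. It is then generated by rays in a half-plane, with mean curvature $(q-1)c/|x|=0$. So it is a hyperplane. Applying this to tangent cones at the points $(y,0)\ne0$, we see that the link is always smooth, and (R3) applies.

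Both $\nu_1$ and $\nu_2$ change sign on $\Cone$. The second assertion therefore follows from the monotonicity of $R$.
\end{proof}

\section{The Uniqueness Theorem}\label{S3}

Let $J=\{\omega_nr^n:\frac35\le r\le\frac45\}$.

\begin{Thm}\label{TU}
For $q$ large and every $v\in J$, the following holds.
\begin{enumerate}
\item[(i)] There is exactly one centered isoperimetric region $E_v$ of volume $v$. We write $\Sigma_v=\partial E_v$.
\item[(ii)] Let $j\not\equiv0$ be a smooth invariant function on $\Sigma_v\cap\{x\ne0\}$, with $|x|^2j$ bounded and $Lj$ constant. Then $Lj$ and $\int_{\Sigma_v}j$ are nonzero and have the same sign.
\item[(iii)] If $\Sigma_v$ is smooth and $\varphi$ is a smooth invariant solution of $L\varphi=1$, then $\varphi\ge r_H^2c/(q-1)$ where $|x|\le\frac12$.
\end{enumerate}
\end{Thm}

In this section we consider sequences with $q\to\infty$ and $r=r_q\in[\frac35,\frac45]$, and we pass freely to subsequences. Constants $C$ do not depend on $q$. Integrals are over $\T$ unless stated otherwise. We put $Y=\sqrt q\,y/r$ and $B_K=\{|Y|\le K\}$.

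\subsection{Sketch of the proof of Theorem \ref{TU}}
\begin{enumerate}
\item Almost all the volume lies over the discs $B_K$, where $R^q$ is asymptotically Gaussian (Lemma \ref{core}). At unit scale the region is close to a metric ball (Lemma \ref{conf}).
\item A weighted distance between two regions cannot have its maximum near the axis $\{x=0\}$. This is proved by blowing up to translating surfaces (Lemma \ref{axis}).
\item Away from the axis, an energy estimate and \eqref{hardy0} show that the difference concentrates on the discs $B_K$ (Proposition \ref{conc}). There it solves an Ornstein--Uhlenbeck equation, whose even solutions are explicit.
\end{enumerate}

\subsection{The Gaussian core}

Set $w=q+2-HR$. By Lemma \ref{grad}, $w\ge1$.

\begin{Lemme}\label{core}
For centered regions of volume $\omega_nr^n$ we have $Hr=q+1+o(1)$, and
\[q\log(R/r)\to-|Y|^2/2\]
smoothly on compact sets of the $Y$-plane. For each $K$ and large $q$, we have $w\ge K^2/4$ outside $B_K$. For Lipschitz $g$,
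\begin{equation}\label{hardy}
\int R^qwg^2\le C\int R^qg^2+\frac Cq\int R^q|\nabla g|^2 .
\end{equation}
\end{Lemme}
\begin{proof}
Since $\omega_n=2\pi\omega_q/n$, we have $\int R^q=2\pi r^n/n$. Let $R_0=R(0)=\max R$.

The metric ball of $M$ of volume $v$ has radius at least $r$. By the divergence theorem in $[-\frac12,\frac12]^2\times\R^q$, its perimeter is at most $nv/r$. Hence $qv=\int_\Sigma x\cdot\nu\le R_0\,nv/r$, that is, $R_0\ge qr/n$.

Equation \eqref{eq} at $y=0$ and Lemma \ref{grad} give $HR_0=q-1+\mu$ with $0\le\mu\le2$. By Lemma \ref{grad} again, $R^q\ge R_0^q/C$ on $B_1$. The value of $\int R^q$ then gives $R_0\le r(1+C/q)\le1$.

Where $w\le4$ we have $R\ge\frac12$. It follows that $R^{q-2}(w-3)\ge R^q(w/4-9)$ everywhere, and \eqref{hardy0} implies \eqref{hardy}.

By Lemma \ref{grad}, the functions $q\log(R/R_0)$ are locally uniformly Lipschitz in $Y$. By \eqref{eq} and elliptic estimates they converge smoothly to a function $U\le U(0)=0$. Writing $\mu$ also for its limit, we have
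\begin{equation}\label{limU}
\Delta U+\tfrac12|\nabla U|^2+U=-\mu,\qquad|\nabla U|^2+2U\le4-2\mu,\qquad\int_{\R^2}e^U<\infty .
\end{equation}
The function $f=e^{U/2}$ is Lipschitz and square integrable, so it tends to $0$ at infinity. It solves $\Delta f=-\frac12(\mu+U)f$, so $f$ and $\nabla f$ decay exponentially. Multiplying this equation by $Y\cdot\nabla f$ and by $f$ gives
\[\int_{\R^2}(\mu+U)e^U=\int_{\R^2}e^U,\qquad\int_{\R^2}|\nabla U|^2e^U=2\int_{\R^2}e^U .\]
Thus the gradient inequality in \eqref{limU} is an equality after integration against $e^U$, hence everywhere. At $Y=0$ this gives $\mu=2$. Then $\Delta U=-2$ and $|\nabla U|^2=-2U$. So $U+|Y|^2/2$ is harmonic, nonnegative and zero at the origin. It vanishes identically.

It follows that $w\to1+|Y|^2/2$. The bound outside $B_K$ follows from the monotonicity of $R$. By \eqref{hardy} with $g=1$, the complement of $B_K$ carries at most a fraction $C/K^2$ of $\int R^q$. Hence $\int R^q=(2\pi+o(1))R_0^qr^2/q$, which gives $(R_0/r)^q\to1$.
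\end{proof}

\subsection{Confinement}

\begin{Lemme}\label{conf}
We have $R-\sqrt{(r^2-|y|^2)_+}\to0$ uniformly. If $\limsup r<1/\sqrt2$, then $p\notin\overline E$ for large $q$.
\end{Lemme}
\begin{proof}
The lower bound for $R$ follows from Lemmas \ref{grad} and \ref{core}. For the other assertions, fix a smooth function $b$ on $\T$ with $|\nabla b|\le\kappa<1$ and $b\le0$ near $0$. Such functions approximate $|y|$ uniformly. Let $s=\sqrt{r_H^2-|x|^2}$. It suffices to prove that $b\le s$ on $\overline E$ for large $q$.

Suppose that $t=\max_{\overline E}(b-s)>0$. The maximum is attained at a point $z_0=(y_0,x_0)\in\Sigma$. We claim that $s(z_0)^2\le C/q$. If $s(z_0)>0$, the function $\Psi=\frac12(|x|^2+(b-t)^2)$ has a local maximum on $\Sigma$ at $z_0$. By (R2), it cannot be strictly subharmonic near $z_0$, even if $z_0$ is singular. On the other hand,
\[\Delta_\Sigma\Psi\ge q-C-H|\nabla\Psi|\ \text{ near }z_0,\qquad|\nabla\Psi(z_0)|^2\le r_H^2-(1-\kappa^2)s(z_0)^2,\]
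where $\nabla\Psi$ is the ambient gradient. Since $Hr_H=q+1$, the claim follows.

Hence $w(y_0)\le C$, and $y_0\to0$ by Lemma \ref{core}. Then $t\le b(y_0)\le0$, a contradiction.
\end{proof}

\subsection{Variations}

We treat differences of regions and solutions of the linearized equation together. Set
\[h_0=(q-1)(cR^{-2}-r_H^{-2}).\]
By Lemmas \ref{grad} and \ref{core}, $0\le h_0\le Cw/R^2$ and $r^2h_0\to|Y|^2/2$ smoothly on compact sets.

\begin{Def}
A \textbf{variation} consists of data of one of the following two kinds.
\begin{enumerate}
\item[(N)] Two distinct centered regions $E_1,E_2$ of the same volume $v\in J$, of types 1 and 2 respectively. We set $\zeta=R_1-R_2$, $h=H_1-H_2$ and
\[\delta(z)=\min\Big\{1,\frac q{|x|}\big(\dist(z,\Sigma_1)+\dist(z,\Sigma_2)\big)\Big\}.\]
\item[(L)] A $\sigma$-invariant centered region $E_1=E_2$ of volume $v\in J$, and a smooth invariant function $j\not\equiv0$ on $\Sigma\cap\{x\ne0\}$. We require that $|x|^2j$ be bounded, and that $h:=-Lj$ be either a constant or $h_0$. We set $\zeta=j/c$ and $\delta=q|j|/|x|$.
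\end{enumerate}
In both cases $\delta$ is defined on $(\Sigma_1\cup\Sigma_2)\cap\{x\neq0\}$. We put
\[\bar R=\max(R_1,R_2),\qquad u=R_1^q+R_2^q,\qquad\|\zeta\|^2=\int u\zeta^2\Big/\int u .\]
\end{Def}

By Lemma \ref{grad}, the functions $R_i^2$ are uniformly Lipschitz and $c\ge R/r_H$. In both cases this gives
\begin{equation}\label{zd}
\bar R(y)\,|\zeta(y)|\le C\,\delta(y,x)\qquad\text{when }|x|=\bar R(y)>0 .
\end{equation}
Subtracting or linearizing \eqref{eq} gives, on $\{R_1,R_2>0\}$,
\begin{equation}\label{lin}
\dv(\mathsf a\nabla\zeta)-\mathsf b\cdot\nabla\zeta+\mathsf e\,\zeta=-h,\qquad\mathsf e=\frac{(q-1)c_2}{R_1R_2}.
\end{equation}
Here $\mathsf a$ and $R_1\mathsf b/(q-1)$ are the derivatives of $X$ and $c$ with respect to $\nabla R$, averaged over the segment from $\nabla R_2$ to $\nabla R_1$. By Lemma \ref{core}, in the variable $Y$ this equation reads
\begin{equation}\label{OU}
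\mathcal L_q\zeta=-r^2h/q,\qquad\mathcal L_q\to\mathcal L:=\Delta-Y\cdot\nabla+1,
\end{equation}
with smooth local convergence of the coefficients.

Fix a nonnegative bump function $\chi(Y)$ of integral one, supported in $B_1$, and let $\bar h=|\int\chi h\,dY|$. The properties of $h_0$, and \eqref{OU} tested with $\chi$, give
\begin{equation}\label{hb}
|h|\le C\bar h\,w_i/R_i^2\quad(i=1,2),\qquad\bar h\le Cq\int_{B_1}|\zeta|\,dY\le Cq\|\zeta\| .
\end{equation}

The function $\delta|x|^{q/4}$ tends to $0$ as $x\to0$. So it has a positive maximum $\mathfrak m$, attained at a point $z_q=(y_q,x_q)$ with $y_q\in[0,\frac12]^2$. Put $s_q=|x_q|$ and $\delta_q=\delta(z_q)$.

\subsection{Blow-up near the axis}

\begin{Lemme}\label{axis}
For every sequence of variations, $\liminf s_q>0$.
\end{Lemme}

\noindent\textbf{Idea of the proof.} Near the axis, at the scale $R/q$, equation \eqref{eq} becomes the translator equation. Lemma \ref{type} excludes narrow slits, so the only possible limits are a plane and the bowl. Neither carries a Jacobi field with the decay imposed by the weight.

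\begin{proof}
Suppose that $s_q\to0$. By Lemma \ref{conf}, $|y_q|\ge\frac35-o(1)$, so both coordinates of $y_q$ exceed $0.3$. Lift the graph of $R_i$ to $\R^2\times(0,\infty)$, move $(y_q,s_q)$ to the origin and dilate by $q/s_q$. Call the result $\Gamma_i$, and let $\tau$ be the vertical coordinate.

\emph{Step 1: compactness.} By \eqref{eq}, on compact sets the mean curvature of $\Gamma_i$ is $(1+o(1))c+o(1)$, since $H_is_q/q\to0$. The curvatures are locally bounded. Otherwise a further blow-up would give a complete nonflat minimal surface in $\R^3$ with Gauss image in a hemisphere, which is impossible. By the monotonicity of $R_i$, the area in balls grows at most quadratically.

So $\Gamma_i$ converges smoothly, perhaps with multiplicity, to a complete embedded translator $\Gamma_i^\infty$ with $c\ge0$, possibly empty. On each component, either $c\equiv0$ and the component is a vertical plane, or $c>0$ and it is one of the graphs in (R5).

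By the choice of $z_q$, on compact sets
\begin{equation}\label{decay}
\delta\le(1+o(1))\,\delta_q\,e^{-\tau/4}.
\end{equation}
In case (N), $\delta_q\le1$. Thus every point of either limit at height $\tau>0$ is within $e^{-\tau/4}$ of the other limit. This also holds in case (L), where the limits are equal. One limit contains the origin and all components are unbounded above, so both limits are nonempty.

\emph{Step 2: the limits are the same plane or the same bowl, with multiplicity one.} Consider the vertical planes that are components of $\Gamma_i^\infty$ or are asymptotic to a component. By Step 1 they form the same finite family $\mathcal P$ for $i=1$ and $i=2$. By embeddedness these planes are parallel.

If $\mathcal P$ is empty, each limit is a single bowl with multiplicity one, because $\Gamma_i$ is a graph. Two bowls that approach each other exponentially coincide.

Now let $\Pi\in\mathcal P$. Call the mirror $\{y_k=\frac12\}$ \emph{visible} if, after rescaling, it stays at bounded distance from the origin. The family $\mathcal P$ is symmetric in each visible mirror, so $\Pi$ is parallel or perpendicular to it.

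Suppose that $\{y_1=\frac12\}$ is visible and parallel to $\Pi$. Then $\Pi$ meets the interior of the limit of the sectors $\{|y_1-\frac12|\le|y_2-\frac12|\}$. Over these sectors, Lemma \ref{type} and the mirror symmetries give $|\nu_1|\le2|\nu_2|$ on $\Gamma_1$. This is impossible on a sheet close to $\Pi$. The same argument with $\Gamma_2$ applies to the other mirror. So $\Pi$ is perpendicular to every visible mirror.

Choose $k$ such that the normal of $\Pi$ has a nonzero $k$-th component. The mirror $\{y_k=\frac12\}$ is not visible, so $\nu_k\ge0$ on $\Gamma_1$ and $\Gamma_2$ in every compact set. But consecutive sheets close to the planes of $\mathcal P$ have opposite normals. Hence there is only one sheet. A bowl would cross it. So $\Gamma_1^\infty=\Gamma_2^\infty=\Pi$, with multiplicity one.

\emph{Step 3: a Liouville argument.} In case (N), Step 2 gives $\delta_q\to0$, and on compact sets $\Gamma_1$ is the normal graph over $\Gamma_2$ of a function $f_q$. In case (L), put $f_q=qj/s_q$. In both cases $f_q/\delta_q$ solves a linear elliptic equation whose right side has size $s_q|h|/(q\delta_q)$.

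On $B_1$, \eqref{zd} gives $|\zeta|\le C\mathfrak m r^{-q/4}=C\delta_q(s_q/r)^{q/4}$. By \eqref{hb}, the right side is at most $Cqs_q^{-1}(s_q/r)^{q/4}$, which tends to $0$. By \eqref{decay}, $f_q/\delta_q$ converges to a function $f$ on the limit surface such that
\[\Delta f+\nabla\tau\cdot\nabla f+|A|^2f=0,\qquad|f|\le e^{-\tau/4},\qquad|f(0)|=1 .\]
On a vertical plane, $g=e^{\tau/4}f$ solves $\Delta g+\frac12\partial_\tau g=\frac3{16}g$, so $|g|$ has no positive maximum. On the bowl, $c$ is a positive solution of the equation for $f$, and $f/c\to0$ at infinity. So $f=0$ by the maximum principle. Both cases are contradictory.
\end{proof}

\subsection{Concentration in the core}

\begin{Prop}\label{conc}
Along a subsequence of any sequence of variations, $\zeta/\|\zeta\|$ and $r^2h/(q\|\zeta\|)$ converge smoothly on compact sets of the $Y$-plane. The limits $\zeta_\infty$ and $h_\infty$ satisfy $\mathcal L\zeta_\infty=-h_\infty$. The function $\zeta_\infty$ is even, and has norm one in $L^2$ of the standard Gaussian measure.
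\end{Prop}
\begin{proof}
Convergence and the equation follow from \eqref{OU} and \eqref{hb}. We must show that no part of $\int u\zeta^2$ escapes from the discs $B_K$. By Lemma \ref{axis}, $s_q\ge2s_0$ for some fixed $s_0>0$. Constants may now depend on $s_0$.

\emph{Step 1: the set $\{\bar R\le s_0\}$.} On the disc of radius $1/q$ about $y_q$, Lemmas \ref{grad} and \ref{conf} show that \eqref{lin} is uniformly elliptic, that $|\mathsf b|+|\mathsf e|\le Cq$, and that $u\ge s_q^q/C$. The local maximum estimate and \eqref{hb} give $s_q^q\,\zeta(y_q)^2\le q^C\int u\zeta^2$. Since $\delta_q\le q|\zeta(y_q)|/s_q$, we obtain $\mathfrak m^2s_q^{q/2}\le q^C\int u\zeta^2$. By \eqref{zd}, $u\zeta^2\le C\mathfrak m^2\bar R^{q/2-2}$. Therefore
\begin{equation}\label{small}
\int_{\{\bar R\le s_0\}}u\zeta^2\le q^C2^{-q/2}\int u\zeta^2 .
\end{equation}

\emph{Step 2: an energy estimate.} By Lemma \ref{conf} there is a cutoff $\eta$ with $|\nabla\eta|\le C$, equal to $1$ on $\{\bar R\ge s_0\}$ and supported in $\{R_1,R_2\ge s_0/4\}$. On its support the slopes are bounded. We claim that
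\begin{equation}\label{cacc}
\int\eta^2u|\nabla\zeta|^2\le Cq\int u\zeta^2+C\int\eta^2u\,|h\zeta| .
\end{equation}
In case (L), equation \eqref{lin} is $\dv(R^{q-1}\mathsf a\nabla\zeta)=-R^{q-1}(\mathsf e\zeta+h)$, and we test it with $\eta^2\zeta$.

In case (N), put $u_i=R_i^q$, $g_i=qR_i^{q-1}$ and $N_i=(X_i,c_i)$. The $N_i$ are unit vectors and $(\nabla u_i,g_i)=g_iW_iN_i$. Hence
\[(X_1-X_2)\cdot\nabla(u_1-u_2)+(c_1-c_2)(g_1-g_2)=\tfrac12(g_1W_1+g_2W_2)|N_1-N_2|^2\ge\frac qC\,u|\nabla\zeta|^2 .\]
We have $|u_1-u_2|\le Cqu|\zeta|$. Also $g_1-g_2=(q-1)(u_1-u_2)/R'$ for some $R'$ between $R_1$ and $R_2$. Thus
\[\Big|(q-1)\Big(\frac{c_1}{R_1}-\frac{c_2}{R_2}\Big)(u_1-u_2)-(c_1-c_2)(g_1-g_2)\Big|\le Cq^2u\zeta^2 .\]
Now test the difference of the two equations \eqref{eq} with $\eta^2(u_1-u_2)/q$, and absorb the term containing $\nabla\eta$ by Young's inequality. This proves \eqref{cacc}.

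\emph{Step 3.} Let $\tilde u=R_1^qw_1+R_2^qw_2$ and $\mathcal N=\int\eta^2\tilde u\zeta^2$. By \eqref{hardy}, $\int\tilde u\le C\int u$. Using \eqref{hardy} with $g=\eta\zeta$, then \eqref{cacc} and \eqref{hb}, we find
\[\mathcal N\le C\int u\zeta^2+C\|\zeta\|\int\eta^2\tilde u|\zeta|\le C\int u\zeta^2+C\Big(\mathcal N\int u\zeta^2\Big)^{1/2}.\]
So $\mathcal N\le C\int u\zeta^2$. Outside $B_K$ we have $\tilde u\ge K^2u/4$. Together with \eqref{small}, this shows that the complement of $B_K$ carries at most a fraction $C/K^2+o(1)$ of $\int u\zeta^2$.
\end{proof}

\subsection{Proof of Theorem \ref{TU}}

The operator $\mathcal L$ multiplies the Hermite polynomials of degree $k$ by $1-k$. So an even solution of $\mathcal L\zeta_\infty=-h_\infty$ in Gaussian $L^2$ is determined by $h_\infty$.

Consider a sequence of variations with $h$ constant. Then $\zeta_\infty=-h_\infty=\pm1$. Let $R'$ be any function between $R_1$ and $R_2$. The integral of $\bar R^{q-2}$ outside $B_K$ is at most $(C/K^2+o(1))\int u$, because $\bar R^{q-2}\le4u+2^{2-q}$ and $r\geq\frac35$. By the Cauchy--Schwarz inequality and Proposition \ref{conc}, for large $q$,
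\begin{equation}\label{sign}
-h\quad\text{and}\quad\int\zeta\,(R')^{q-1}\quad\text{are nonzero and have the same sign.}
\end{equation}

\emph{(i)} In case (N) we have $0=\int(R_1^q-R_2^q)=q\int\zeta\,(R')^{q-1}$ for a suitable $R'$, contrary to \eqref{sign}. So for large $q$, a region of type 1 and a region of type 2 with the same volume coincide. Applied to $E$ and $\sigma E$, this shows that every centered region is $\sigma$-invariant, hence of both types. Uniqueness follows.

\emph{(ii)} This is \eqref{sign} in case (L), since $\int_\Sigma j=q\omega_q\int\zeta R^{q-1}$.

\emph{(iii)} By \eqref{eq}, the admissible function $j=(q-1)r_H^{-2}\varphi-c$ satisfies $Lj=-h_0$. In Proposition \ref{conc} we get $h_\infty=\kappa|Y|^2/2$ with $\kappa\ge0$. Hence $\zeta_\infty=\kappa(|Y|^2/2-2)$, and $\kappa>0$. So for large $q$, $j$ is negative at $Y=0$ and positive on $\partial B_3$.

Let $f_1$ and $f_2$ be the restrictions of $\max(-j,0)$ to the parts of $\Sigma$ over $B_3$ and over its complement. Then $\Q(f_i)=-\int_\Sigma f_ih_0\le0$, with strict inequality for $i=1$. If $f_2\ne0$, a combination of mean zero contradicts (R2). Thus $j\ge0$ outside $B_3$, and in particular where $|x|\le\frac12$.\qed

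\section{Proof of Theorem \ref{T1}: the singular volume}\label{S4}

From now on $q$ is large and \emph{fixed}, and constants may depend on it. Until Subsection \ref{tori}, $I$ is the profile of $M$.

\subsection{Existence of the singularity}

By compactness and Theorem \ref{TU}(i), $E_v$ depends continuously on $v\in J$ in $L^1$. By (R1), $\Sigma_v$ and $H$ are continuous in $v$ too. By Lemma \ref{conf}, $p\notin\overline{E_v}$ for $r=\frac35$, and $p\in E_v$ for $r=\frac45$. Let
\[v_*=\min\{v\in J:p\in\overline{E_v}\}.\]
Then $v_*$ is interior to $J$ and $p\in\Sigma_{v_*}$. Lemma \ref{conf} also gives $r_*\to1/\sqrt2$ as $q\to\infty$.

A tangent cone of $E_{v_*}$ at $p$ is invariant under $z\mapsto-z$, so it is not a half-space. By Lemma \ref{cones}, $p$ is singular with tangent cone $\Cone$. The other three points $(y,0)$ with $2y\in\Z^2$ lie inside $E_v$ for all $v\in J$, by Lemma \ref{conf}. So $p$ is the only singular point of $\Sigma_{v_*}$, and $\Sigma_v$ is smooth for $v<v_*$. This proves assertions 1 and 2 in $M$.

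Let $\rho$ be the distance to $p$, or to the origin after a blow-up, and let $\eps=\eps(v)=\min_{\Sigma_v}\rho$. Let $S$ be the leaf contained in $\{|x|^2<(q-1)|y|^2\}$ at distance $1$ from the origin.

\begin{Lemme}\label{blow}
Let $v_k\to v_*$ with $v_k\le v_*$, and let $s_k\to0$ with $\eps(v_k)/s_k\to\vartheta<\infty$. Then $(\Sigma_{v_k}-p)/s_k$ converges smoothly to $\vartheta S$ if $\vartheta>0$, and smoothly away from the origin to $\Cone$ if $\vartheta=0$. In particular $|\nabla^mA|\le C_m\rho^{-1-m}$ for $v\le v_*$ close to $v_*$.
\end{Lemme}
\begin{proof}
A limit is an invariant area minimizing boundary. Its tangent cone at infinity is $\Cone$, by Lemma \ref{cones} and the symmetry $z\mapsto-z$. By (R4) and the same symmetry, the limit is $\Cone$ or a leaf. Its distance from the origin is $\vartheta$. If $\vartheta>0$, the limit region omits the origin, and its slices $\{y=\text{const}\}$ are balls centered at $x=0$. This determines the side.
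\end{proof}

\subsection{The expansion of the leaf at infinity}

Let $\lambda<\lambda'$ be the roots of $\lambda^2-d\lambda+2q=0$, and set
\[\alpha=\lambda-1,\qquad\alpha'=\lambda'-1,\qquad N=\lambda'/\lambda,\qquad k=\lceil N\rceil .\]
Then $1<\alpha<2<\alpha'$ and $\beta=d/\lambda=N+1$. The discriminant $(d-4)^2-8$ is not a square, so $\beta$ and $N$ are irrational. On $\Cone$ we have $|A|^2=q/\rho^2$, and therefore
\begin{equation}\label{ind}
L\rho^{-\gamma}=(\gamma-\alpha)(\gamma-\alpha')\rho^{-\gamma-2}.
\end{equation}

By (R4), $S$ is $O(2)\times O(q)$-invariant. It inherits the monotonicity of Lemma \ref{sym}, which is strict by the maximum principle. So $S=\{|y|=a(|x|)\}$, where $a(s)$ is even and analytic, $a(0)=1$, and for $s>0$
\[\frac{a''}{1+a'^2}+(q-1)\frac{a'}s=\frac1a,\qquad0<sa'<a .\]
The last inequality is the condition $z\cdot\nu\neq0$.

\begin{Lemme}\label{ode}
For large $s$ we have $a(s)=s\,\Phi(s^{-\lambda},s^{-\lambda'})$, where $\Phi$ is analytic near $(0,0)$ and both of its first partial derivatives at $(0,0)$ are nonzero.
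\end{Lemme}

\noindent\textbf{Idea of the proof.} The leaf is an orbit joining a saddle to a node, and we must show that it is not analytic at the node. Its Taylor coefficients at the saddle are positive, while the equation forbids positive coefficients at the node. A related analysis of Taylor coefficients at a node appears, for a different equation, in \cite{MRRS22}.

\begin{proof}
Put $\xi=a'^2/(1+a'^2)$ and $F=q-s/(aa')$. The equation becomes
\begin{equation}\label{sys}
s\frac{d\xi}{ds}=2\xi(1-F),\qquad s\frac{dF}{ds}=\frac{(q-F)\big((q+1)\xi-(1+\xi)F\big)}{1-\xi}.
\end{equation}
The orbit goes from $(0,0)$ at $s=0$ to $(1/q,1)$ at $s=\infty$. The inequality $sa'<a$ reads $q+1-F<1/\xi$. At a point with $F=1$ it would give $\xi<1/q$, and so $dF/ds<0$. Hence $F<1$ always, and $\xi$ increases. Near $s=0$, both $\xi$ and $F$ are analytic in $s^2$, and $\xi\sim s^2/q^2$. So $F$ is an analytic function of $\xi\in[0,1/q)$, and
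\begin{equation}\label{abel}
2\xi(1-\xi)(1-F)F'=(q-F)\big((q+1)\xi-(1+\xi)F\big).
\end{equation}

\emph{Step 1: positivity at $\xi=0$.} Write $F=\sum_{j\ge1}f_j\xi^j$ and $F^2=\sum b_j\xi^j$. Equation \eqref{abel} gives $f_1=q(q+1)/(q+2)\ge q-1$ and, for $j\ge2$,
\[(q+2j)f_j=(2j-2q-3)f_{j-1}+3b_j+(j-2)(b_j-b_{j-1}).\]
Thus $(q+4)f_2\ge(q-2)f_1$, so $f_2\ge f_1/2$. We show by induction that $f_j\ge f_{j-1}$ for $j\ge3$. The induction hypothesis gives
\[b_j-b_{j-1}=f_1f_{j-1}+\sum_{i=1}^{j-2}f_i(f_{j-i}-f_{j-1-i})\ge f_1f_{j-1}-\tfrac12f_1f_{j-2}\ge0 .\]
Also $b_j\ge2f_1f_{j-1}$. Hence $(q+2j)f_j\ge(2j+4q-9)f_{j-1}\ge(q+2j)f_{j-1}$. So all the $f_j$ are positive.

\emph{Step 2: $F$ is not analytic at $\xi=1/q$.} Suppose that it is. By Pringsheim's theorem, the series of Step 1 has radius of convergence greater than $1/q$. Put $\eta=\xi-1/q$ and $g=F-1=\sum_{j\ge1}g_j\eta^j$. Then all the $g_j$ are positive, and $g_1\ge q$ by convexity. Equation \eqref{abel} can be written
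\[g-q\eta=\xi g\left[\Big(\frac{2g'}q-1\Big)+\frac{2g'}q\cdot\frac{g-q\eta}{q-1-g}\right].\]
As series in $\eta$, the functions $\xi$, $g$ and both terms of the bracket have nonnegative coefficients. Comparing the coefficients of $\eta^j$ gives $g_j\ge2jg_1g_j/q^2$ for all $j\ge2$. This is false for large $j$.

\emph{Step 3.} The linearization of \eqref{sys} at $(1/q,1)$ has matrix
$\left(\begin{smallmatrix}0&-2/q\\q^2&-d\end{smallmatrix}\right)$,
with eigenvalues $-\lambda$ and $-\lambda'$. Their ratio is positive and irrational. By Poincar\'e's linearization theorem, there are analytic coordinates in which the orbit is $(K_1s^{-\lambda},K_2s^{-\lambda'})$.

The eigenvectors are $(2,q\lambda)$ and $(2,q\lambda')$, so both coordinate axes are analytic graphs over $\xi$. By Step 2, $K_1K_2\ne0$. Finally,
\[\frac as=\frac{\sqrt{(1-\xi)/\xi}}{q-F}\]
is analytic in $(\xi,F)$. Its logarithmic derivatives along the two eigenvectors are $q(\lambda-q)/(q-1)$ and $q(\lambda'-q)/(q-1)$, and neither is zero.
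\end{proof}

Consider the leaves $S_\tau=\tau^{1/\lambda}S$. Let $\psi>0$ be their normal velocity, so that $L\psi=0$. Let $\partial$ denote the derivative in $\tau$ along the orthogonal trajectories. Put $\psi_i=\partial^{i-1}\psi$, evaluated at $\tau=1$.

\begin{Lemme}\label{model}
On $S$, the function $\psi$ is comparable to $\rho^{-\alpha}$, and $|\psi_i|\le C\rho^{1-i\lambda}$ for $i<k$. Moreover
\[\Lambda:=\lim_{s\to\infty}\int_{S\cap\{|x|<s\}}\psi\,L\psi_k\]
exists and is not zero.
\end{Lemme}
\begin{proof}
Put $\omega=\tau s^{-\lambda}$. The leaf $S_\tau$ is given by $a(s,\tau)=s\,\Phi(\omega,\omega^N)$. Therefore
\[\psi=\frac{a_\tau}{\sqrt{1+a_s^2}}=s^{1-\lambda}P_1(\omega),\qquad\partial=\partial_\tau-\frac{a_\tau a_s}{1+a_s^2}\partial_s=\partial_\tau+s^{1-\lambda}P_0(\omega)\partial_s .\]
Here $P_0$ and $P_1$ are convergent sums of powers of $\omega$, whose exponents are nonnegative integers or at least $N-1$. By Lemma \ref{ode}, $P_1(0)\ne0$, and the first term of $P_1$ with a nonintegral exponent is $b\,\omega^{N-1}$ with $b\ne0$. By induction, $\partial^{i-1}\psi=s^{1-i\lambda}P_i(\omega)$, where
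\[P_{i+1}=P_i'+P_0\big((1-i\lambda)P_i-\lambda\omega P_i'\big).\]
So for $i\leq k$ the integral exponents of $P_i$ are nonnegative, and its first term with a nonintegral exponent is $b(N-1)\cdots(N-i+1)\,\omega^{N-i}$.

For $i<k$, $P_i$ is therefore bounded near $0$. For $i=k$ the nonintegral term dominates, and $\psi_k$ is asymptotic to a nonzero multiple of $s^{1-N\lambda}=s^{-\alpha'}$. These asymptotics can be differentiated. Since $\alpha+\alpha'=d-2$, the boundary term in Green's formula for $\psi$ and $\psi_k$ tends to a nonzero multiple of $\alpha-\alpha'$.
\end{proof}

\subsection{Weighted estimates for the Jacobi operator}

In this subsection and the next, $v<v_*$ is close to $v_*$.

\begin{Lemme}\label{weight}
Let $\alpha<\gamma<\alpha'$. Every smooth invariant function $f$ on $\Sigma_v$ satisfies
\[\sup\rho^\gamma|f|\le C_\gamma\sup\rho^{\gamma+2}|Lf| .\]
\end{Lemme}
\begin{proof}
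Otherwise there is a sequence $v\to v_*$ with $\sup\rho^\gamma|f|=1$ and $\sup\rho^{\gamma+2}|Lf|\to0$. If the points where $\rho^\gamma|f|=1$ tend to $p$, rescale them to distance one. By Lemma \ref{blow}, we obtain a nonzero Jacobi field $f$ on $\Cone$, on a dilate of $S$, or on $\Sigma_{v_*}\setminus\{p\}$, such that $\rho^\gamma|f|$ attains its supremum.

On $\Cone$ this contradicts the maximum principle, since $L\rho^{-\gamma}<0$ by \eqref{ind}. On a dilate of $S$, the quotient $f/\psi$ tends to $0$ at infinity, so $f=0$.

On $\Sigma_{v_*}$, choose $\gamma'\in(\gamma,\alpha')$. Near $p$, the functions $\rho^{-2}$ and $\rho^{-\gamma'}$ are strict supersolutions. The maximum principle gives $|f|\le C\rho^{-2}+\kappa\rho^{-\gamma'}$ for every $\kappa>0$, with $C$ independent of $\kappa$. So $|x|^2f$ is bounded, contrary to Theorem \ref{TU}(ii).
\end{proof}

In particular there is a unique invariant solution $\varphi$ of $L\varphi=1$ on $\Sigma_v$, and $|\varphi|\le C\rho^{-2}$. As $v\to v_*$, it converges to a solution on $\Sigma_{v_*}\setminus\{p\}$ with the same bound. By Theorem \ref{TU}(ii), this limit is unique, and $\int_{\Sigma_v}\varphi$ has a positive limit.

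By the implicit function theorem, the invariant hypersurfaces of constant mean curvature near $\Sigma_v$ form a smooth family parametrized by $H$. Its inward normal velocity is $\varphi$. By \cite[Theorem 1]{Nar18}, the boundaries $\Sigma_{v'}$ with $v'$ close to $v$ belong to this family. We may therefore use $t=H(v)-H(v_*)>0$ as a smooth parameter. Writing $v=V(t)$, we have
\begin{equation}\label{first}
I'(v)=H(v),\qquad V'(t)=-\int_{\Sigma_v}\varphi,\qquad-\infty<\lim_{t\to0}V'(t)<0 .
\end{equation}
Let $z_t$ be a point of $\Sigma_v$ nearest to $p$, and put $\mu=\lambda\varphi(z_t)/\eps$.

\begin{Lemme}\label{speed}
As $t\to0$, the functions $\varphi(p+\eps\,\cdot)/(\eps\mu)$ converge smoothly to $\psi$ on compact subsets of $S$. Moreover $\mu=\eps^{-\lambda+o(1)}$ and $t=\eps^{\lambda+o(1)}$. For every small $\kappa>0$ and every $m\geq0$,
\begin{equation}\label{phi1}
|\nabla^m\varphi|\le C_{m,\kappa}\,\rho^{1-m}\theta,\qquad\text{where }\theta:=\mu\,(\rho/\eps)^{-\lambda+\kappa}.
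\end{equation}
\end{Lemme}
\begin{proof}
For small $s\ge\eps$, let $\mathcal M(s)=\sup_{s\le\rho\le2s}\varphi$. By Theorem \ref{TU}(iii) and Lemma \ref{blow}, $\varphi\ge0$ near $p$ and $\mathcal M(s)\ge1/C$. By Harnack's inequality, along any sequence as in Lemma \ref{blow}, the functions $\varphi(p+s\,\cdot)/\mathcal M(s)$ subconverge to a positive Jacobi field $f$ on the limit.

On $S$, such an $f$ is a multiple of $\psi$. Indeed, subtract from $f$ the largest multiple of $\psi$ that lies below it. If the remainder is not zero, its quotient by $\psi$ tends to $0$ along a divergent sequence. Harnack's inequality on the connected sets $\{\rho=\text{const}\}$ and the maximum principle then give a contradiction. Since $\psi=1/\lambda$ where $\rho=1$, the first assertion follows, and $\mathcal M(\eps)$ is comparable to $\eps\mu$.

On $\Cone$, such an $f$ is a nonnegative combination of $\rho^{-\alpha}$ and $\rho^{-\alpha'}$. Indeed, its mean over the link has this form and dominates its other Fourier modes, whose exponents lie outside $[-\alpha',-\alpha]$. Hence there are $K$ and $s_0$ such that
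\[\mathcal M(2s)\le2^{-\alpha+\kappa}\mathcal M(s)\qquad\text{for }K\eps\le s\le s_0 .\]
Iterating gives $\varphi\le C\rho\theta$ for $\rho\le s_0$. Since $\mathcal M(s_0/2)\ge1/C$, we get $\mu\ge\eps^{-\lambda+\kappa}/C$, and so $\rho\theta\ge1/C$ everywhere. As $\varphi$ is bounded on $\{\rho\ge s_0\}$, \eqref{phi1} holds for $m=0$. Schauder estimates at the scale $\rho$ give it for all $m$.

Lemma \ref{weight} with $\gamma=\alpha+\kappa$ gives $\mu\le C\eps^{-\lambda-\kappa}$. Thus $\mu=\eps^{-\lambda+o(1)}$. Finally, $\eps$ is locally Lipschitz in $t>0$, and $d\eps/dt=\varphi(z_t)=\eps^{1-\lambda+o(1)}$ almost everywhere. Integration gives $t=\eps^{\lambda+o(1)}$.
\end{proof}

\subsection{The critical exponent}

Let $\partial$ now denote the derivative in $t$ along the orthogonal trajectories of the $\Sigma_v$, and put $\varphi_i=\partial^{i-1}\varphi$. In a flat space, the derivative of the induced metric is a multiple of $\varphi A$, and $\partial A$ is a combination of $\nabla^2\varphi$ and $\varphi A^2$. Differentiating $L\varphi=1$ and \eqref{first}, we obtain for $i\ge2$
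\begin{equation}\label{higher}
L\varphi_i=\mathcal F_i,\qquad V^{(i)}(t)=-\int_{\Sigma_v}(\varphi_i+\mathcal G_i).
\end{equation}
Here $\mathcal F_i$ and $\mathcal G_i$ are universal sums of contractions of covariant derivatives of $A,\varphi_1,\dots,\varphi_{i-1}$. In each term, the indices of the factors $\varphi_l$ add up to $i$. If every $\varphi_l$ scales as a length, then $\mathcal F_i$ scales as an inverse length and $\mathcal G_i$ as a length. Since $L\psi$ is also constant, the $\psi_i$ satisfy the same equations on $S$.

Fix a small $\kappa>0$. We claim that
\begin{equation}\label{bounds}
|\nabla^m\varphi_i|\le C\rho^{1-m}\theta^i\ \ (i<k),\qquad|\nabla^m\mathcal F_i|\le C\rho^{-1-m}\theta^i,\ \ |\mathcal G_i|\le C\rho\,\theta^i\ \ (2\le i\le k).
\end{equation}
The bound for $\varphi_1$ is \eqref{phi1}. By Lemma \ref{blow}, the bounds for $\varphi_1,\dots,\varphi_{i-1}$ imply those for $\mathcal F_i$ and $\mathcal G_i$. If $2\le i<k$, then $\gamma=i(\lambda-\kappa)-1$ lies in $(\alpha,\alpha')$. Lemma \ref{weight} and Schauder estimates then give the bound for $\varphi_i$. This proves the claim.

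Next, for $i<k$, the functions $\varphi_i(p+\eps\,\cdot)/(\eps\mu^i)$ converge smoothly to $\psi_i$. For $i=1$ this is Lemma \ref{speed}. For $i\ge2$, by induction, any limit differs from $\psi_i$ by a Jacobi field. This field is $o(\psi)$ at infinity by \eqref{bounds} and Lemma \ref{model}, so it vanishes.

The area of $\Sigma_v\cap\{\rho<s\}$ is at most $Cs^d$, and
\[k\lambda<d<(k+1)(\lambda-\kappa).\]
The first inequality gives $\int_{\Sigma_v}\rho\,\theta^i\le C\eps^{-2i\kappa}$ for $i\le k$. Since $\kappa$ is arbitrary, $V'',\dots,V^{(k-1)}$ and $\int\mathcal G_k$ grow more slowly than any negative power of $t$.

For the remaining term, $L\varphi=1$ gives $\int\varphi_k=\int\varphi\,\mathcal F_k$. We have $|\varphi\mathcal F_k|\le C\theta^{k+1}$. By the second inequality, the tails of this integral are uniformly small at the scale $\eps$, and we may pass to the limit on $S$:
\[\int_{\Sigma_v}\varphi_k=\mu^{k+1}\eps^d\big(\Lambda+o(1)\big).\]
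By Lemma \ref{model}, $\Lambda\ne0$. By Lemma \ref{speed}, $\mu^{k+1}\eps^d=t^{N-k+o(1)}$. Since $N<k$, we conclude that
\[|V^{(k)}(t)|=t^{N-k+o(1)}.\]
By \eqref{first}, $v_*-v$ is comparable to $t$. Moreover $I^{(k+1)}=H^{(k)}$ equals $-V^{(k)}/(V')^{k+1}$ plus a polynomial in $1/V',V'',\dots,V^{(k-1)}$. Since $k+1=\lceil\beta\rceil$ and $N-k=\beta-\lceil\beta\rceil$, this proves \eqref{exponent} in $M$.

\subsection{Passage to compact tori}\label{tori}

Let $I_\ell$ be the profile of $M_\ell=\T\times(\R^q/\ell\Z^q)$, with $\ell$ large, and let $v\in J$. The region $E_v\subset\{|x|\leq1\}$ embeds in $M_\ell$, so $I_\ell(v)\le I(v)$.

Let $E$ be an isoperimetric region of $M_\ell$ of volume $v$. The profile of a closed flat manifold is concave, and the mean curvature of $\partial E$ lies between its one-sided derivatives \cite{BP86,Rit23}. Hence $0\le H\le I(v)/v$. By the monotonicity formula, $\partial E$ is covered by a number of unit balls that is bounded independently of $\ell$ and $v$.

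So for large $\ell$ and each $i$, some slab $\{|x_i-t_i|<1\}$ misses $\partial E$. This slab is connected and has volume greater than $v$, so it misses $E$. Cutting along these slabs embeds $E$ isometrically in $M$. Thus $I_\ell=I$ on $J$, and the isoperimetric regions of $M_\ell$ with these volumes are the translates of the $E_v$. This completes the proof of Theorem \ref{T1}.\qed

\begin{thebibliography}{HIMW19}
\addcontentsline{toc}{section}{Bibliography}

\bibitem[AHL15]{AHL15} B.~Andrews, Z.~Huang, and H.~Li. Uniqueness for a class of embedded Weingarten hypersurfaces in $S^{n+1}$. In \emph{Introduction to Modern Mathematics}, Adv. Lect. Math. 33. International Press, 2015.

\bibitem[BP86]{BP86} C.~Bavard and P.~Pansu. Sur le volume minimal de $\R^2$. \emph{Ann. Sci. \'Ecole Norm. Sup. (4)}, 19:479--490, 1986.

\bibitem[ES19]{ES19} R.~Emparan and R.~Suzuki. Topology-changing horizons at large $D$ as Ricci flows. arXiv:1905.01062, 2019.

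\bibitem[ES23]{ES23} N.~Edelen and L.~Spolaor. Regularity of minimal surfaces near quadratic cones. \emph{Ann. of Math.}, 198:1013--1046, 2023.

\bibitem[GMT83]{GMT83} E.~Gonzalez, U.~Massari, and I.~Tamanini. On the regularity of boundaries of sets minimizing perimeter with a volume constraint. \emph{Indiana Univ. Math. J.}, 32:25--37, 1983.

\bibitem[GNP09]{GNP09} R.~Grimaldi, S.~Nardulli, and P.~Pansu. Semianalyticity of isoperimetric profiles. \emph{Differ. Geom. Appl.}, 27:393--398, 2009. Numbering as in arXiv:1207.5620.

\bibitem[HIMW19]{HIMW19} D.~Hoffman, T.~Ilmanen, F.~Mart\'{\i}n, and B.~White. Graphical translators for mean curvature flow. \emph{Calc. Var. Partial Differential Equations}, 58:117, 2019.

\bibitem[HS85]{HS85} R.~Hardt and L.~Simon. Area minimizing hypersurfaces with isolated singularities. \emph{J. Reine Angew. Math.}, 362:102--129, 1985.

\bibitem[Kol02]{Kol02} B.~Kol. Topology change in General Relativity, and the black-hole black-string transition. arXiv:hep-th/0206220, 2002.

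\bibitem[MN26]{MN26} K.~Marshall-Stevens and G.~Niu. Isoperimetry by stretching. arXiv:2603.12363, 2026.

\bibitem[MNP25]{MNP25} K.~Marshall-Stevens, G.~Niu, and D.~Parise. Generic regularity of isoperimetric regions in dimension eight. arXiv:2511.03795, 2025.

\bibitem[Mor03]{Mor03} F.~Morgan. Regularity of isoperimetric hypersurfaces in Riemannian manifolds. \emph{Trans. Amer. Math. Soc.}, 355:5041--5052, 2003.

\bibitem[MR02]{MR02} F.~Morgan and M.~Ritor\'e. Isoperimetric regions in cones. \emph{Trans. Amer. Math. Soc.}, 354:2327--2339, 2002.

\bibitem[MRRS22]{MRRS22} F.~Merle, P.~Rapha\"el, I.~Rodnianski, and J.~Szeftel. On the implosion of a compressible fluid I: smooth self-similar inviscid profiles. \emph{Ann. of Math.}, 196:567--778, 2022.

\bibitem[Nar18]{Nar18} S.~Nardulli. Regularity of isoperimetric regions that are close to a smooth manifold. \emph{Bull. Braz. Math. Soc.}, 49:199--260, 2018.

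\bibitem[Niu23]{Niu23} G.~Niu. Existence of singular isoperimetric regions. arXiv:2302.06910, 2023.

\bibitem[Ots70]{Ots70} T.~Otsuki. Minimal hypersurfaces in a Riemannian manifold of constant curvature. \emph{Amer. J. Math.}, 92:145--173, 1970.

\bibitem[PR99]{PR99} R.~Pedrosa and M.~Ritor\'e. Isoperimetric domains in the Riemannian product of a circle with a simply connected space form and applications to free boundary problems. \emph{Indiana Univ. Math. J.}, 48:1357--1394, 1999.

\bibitem[Rit23]{Rit23} M.~Ritor\'e. \emph{Isoperimetric Inequalities in Riemannian Manifolds}. Progress in Mathematics 348. Birkh\"auser, 2023.

\bibitem[Ros05]{Ros05} A.~Ros. The isoperimetric problem. In \emph{Global Theory of Minimal Surfaces}, Clay Math. Proc. 2, pages 175--209. Amer. Math. Soc., 2005.

\bibitem[SS86]{SS86} L.~Simon and B.~Solomon. Minimal hypersurfaces asymptotic to quadratic cones in $\R^{n+1}$. \emph{Invent. Math.}, 86:535--551, 1986.

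\bibitem[SX20]{SX20} J.~Spruck and L.~Xiao. Complete translating solitons to the mean curvature flow in $\R^3$ with nonnegative mean curvature. \emph{Amer. J. Math.}, 142:993--1015, 2020.

\bibitem[Wan11]{Wan11} X.-J.~Wang. Convex solutions to the mean curvature flow. \emph{Ann. of Math.}, 173:1185--1239, 2011.

\end{thebibliography}
\end{document}
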